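\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\sC}{\mathscr C}
\newcommand{\st}{\mathfrak s}
\newcommand{\ve}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Pr}{}
\newcommand{\Phr}{\Phi_{\mathrm r}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[A power-law rate for the conformal measure ensemble]{A power-law rate of convergence for the conformal measure ensemble of critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

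\begin{document}

\begin{abstract}
Camia, Conijn and Kiss showed that the clusters of critical site percolation on the triangular lattice have a scaling limit, jointly with their counting measures normalized through the one-arm probability. We prove that the whole ensemble converges at a power-law rate in the mesh $\eta$, with the explicit normalization $\eta^{91/48}$. The main step is a total variation bound for the way in which the loops surround a polynomially large set of points. We also show that the one-arm probability is $Kn^{-5/48}(1+O(n^{-c}))$. This settles the planar one-arm case of a question of Schramm.
\end{abstract}

\maketitle
\tableofcontents

\section{Synopsis}

The conformal measure ensemble of \cite{CCK} describes the areas of all large critical clusters at once. The convergence proved there has no rate, and its normalization involves the one-arm probability, which was known only up to subpolynomial factors. We remove both restrictions for site percolation on the triangular lattice. We do not treat the FK-Ising model, and we do not compute the exponents in our error terms.

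\section{Introduction}

The interfaces of critical percolation converge to the nested conformal loop ensemble $\mathrm{CLE}_6$ \cite{Sm,CN06}. Building on the work of Garban, Pete and Schramm \cite{GPS}, Camia, Conijn and Kiss \cite{CCK} extended this to the individual clusters and their counting measures. The limiting measures have since been identified with the canonical gasket measures of \cite{MS} and with Minkowski content \cite{DMMY,MY}.

Much less is known about rates. Power laws were obtained for Cardy's formula in \cite{MNW,BCL}, and for a single chordal exploration path by Binder and Richards \cite{BR}. Schramm \cite[Problem 3.1]{Sch} asked for estimates of arm probabilities that are sharp up to constants. Du, Gao, Li and Zhuang \cite{DGLZ} used \cite{BR} to answer this for half-plane events and for polychromatic events in the plane. They left open the planar one-arm event, which is the one that normalizes cluster measures, and identified the lack of a rate for the loop ensemble or the radial exploration as the obstacle. The recent preprint \cite{OAI} obtains a pure-power normalization for a different quantity, the length of an FK interface. We know of no earlier rate for the joint law of the clusters or of their measures.

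The natural approach is to iterate a rate for one curve, but then errors compound from each generation of curves to the next. We use instead a replacement scheme in the spirit of Lindeberg. We make a short lattice exploration, compare it with a short $\mathrm{SLE}_6$ in the \emph{same} domain, and let the continuum model fill in the rest in both cases. The errors then add up. When the marked points fall into two distant groups, we treat the groups separately.

Several ingredients are adapted from earlier work. The radial exploration follows \cite{LSW02,Sh}. The passage from a martingale observable to the driving function follows \cite{LSW04,BJK,BR}. The coupling through circuits comes from \cite{Ke,GPS}. The comparison of ratios at nearby scales is used in \cite{DGLZ}, and the comparison of a counting measure with a coarser count in \cite{GPS,CCK}.

\subsection{Definitions and main results}
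Let $\TT$ be the triangular lattice with unit edges. We identify its sites with the hexagonal faces of the dual lattice and colour them red or blue, independently and with equal probabilities. Put
\[
\lambda=5/48,\qquad d=2-\lambda=91/48,\qquad \Lambda_k=[-k,k]^2 .
\]
Let $\sC^\eta_k$ be the family of red clusters of $\eta\TT$ contained in $\Lambda_k$, viewed as closed sets. Let $\pi^\eta$ be the probability that $0$ is joined to $\partial\Lambda_1$ by a red path in $\eta\TT$. We write $d_H$ and $d_P$ for the Hausdorff and Prokhorov distances built on the sup norm.

The main result of \cite{CCK} for percolation (Theorems 2.1, 2.2, 6.1 and 8.2 there) is the following. For each $\delta>0$, the clusters $\cC\in\sC_k^\eta$ of diameter at least $\delta$, together with the measures $(\eta^2/\pi^\eta)\sum_{x\in\cC\cap\eta\TT}\delta_x$, converge in law to a finite family of pairs $(\cC,\mu^0_\cC)$. Two families are close if there is a bijection between them under which $d_H$ and $d_P$ are small. Let $\sC^0_k$ be the family of all limiting clusters. We use the normalization
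\[
\mu^\eta_\cC:=\eta^{91/48}\sum_{x\in\cC\cap\eta\TT}\delta_x .
\]

\begin{thm}\label{thm:main}
There are constants $a,A>0$ such that for every $k>0$ there is $C<\infty$ with the following property. For every $\eta\in(0,1)$, percolation on $\eta\TT$ can be coupled with the limiting ensemble so that, with probability at least $1-C\eta^a$, there is a one-to-one matching between a part of $\sC^\eta_k$ and a part of $\sC^0_k$ such that
\begin{enumerate}[i)]
\item every cluster of diameter at least $C\eta^a$ in either family is matched;
\item every matched pair $(\cC,\cC')$ satisfies
$d_H(\cC,\cC')+d_P(\mu^\eta_\cC,A\mu^0_{\cC'})\le C\eta^a$.
\end{enumerate}
\end{thm}

A \emph{lattice domain} is a bounded simply connected domain which is the interior of a union of closed hexagons. Let $r_D(z)$ be the conformal radius of $D$ at $z$. For a site $z$ of $D$, let $p(D,z)$ be the probability that a red path in $D$ joins $z$ to a hexagon with an edge on $\partial D$.

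\begin{thm}\label{thm:arm}
There are $K,c>0$ such that, uniformly over all lattice domains $D$ of $\TT$ and all sites $z\in D$,
\[
p(D,z)=K\,r_D(z)^{-5/48}\bigl(1+O(r_D(z)^{-c})\bigr).
\]
In particular $\pi^\eta=A\eta^{5/48}(1+O(\eta^c))$, where $A=Kr_{\Lambda_1}(0)^{-5/48}$.
\end{thm}

Both results rest on the next one. Theorem \ref{thm:strong} is a precise version, which also allows two-coloured boundary conditions.

\begin{thm}\label{thm:loops}
There is $a>0$ with the following property. Mark at most $n^a$ points in a lattice domain, with mutual distances at least $n^{1/2}$ and conformal radii in $[n^{1/2},n]$. Record the sets of two or more marked points that are enclosed by the percolation loops, and the colours of these loops. The law of this record is within $Cn^{-a}$, in total variation, of the corresponding law for $\mathrm{CLE}_6$.
\end{thm}

\subsection*{Organization of the paper}
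Section \ref{sec:app} contains two applications, and Section \ref{sec:prelim} collects notation and tools. Sections \ref{sec:stab}--\ref{sec:conv} prove Theorem \ref{thm:loops}. Theorem \ref{thm:arm} is proved in Section \ref{sec:arm}. In Section \ref{sec:approx} we recover clusters and measures from marked points, and Section \ref{sec:main} completes the proof of Theorem \ref{thm:main}.

\section{Applications}\label{sec:app}

In \cite{CCK}, collections of measures are compared, without a cutoff on diameters, in the Hausdorff distance $Dist$ built on $d_P$.

\begin{cor}
There is $a>0$ such that, in the coupling of Theorem \ref{thm:main}, the collections $\{\mu^\eta_\cC:\cC\in\sC^\eta_k\}$ and $\{A\mu^0_\cC:\cC\in\sC^0_k\}$ are within $C\eta^a$ in $Dist$ with probability at least $1-C\eta^a$.
\end{cor}

\begin{proof}
Two connected sites $x\ne y$ have red arms in disjoint discs of radius $|x-y|/3$. By Theorem \ref{thm:arm} this has probability at most $C(\eta/|x-y|)^{2\lambda}$. Summing over $x,y$ gives, for $\delta\ge\eta$,
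\[
\EE\sum_{\cC\in\sC_k^\eta,\ \diam\cC<\delta}\mu_\cC^\eta(\Lambda_k)^2\le C\delta^{2-2\lambda}.
\]
The bound passes to the limit by Fatou's lemma. Take for $\delta$ the threshold in Theorem \ref{thm:main}. Outside probability $C\delta^{1-2\lambda}$, all clusters of diameter less than $\delta$ have mass at most $\delta^{1/2}$, and both families contain such a cluster. All other clusters are matched.
\end{proof}

The second application concerns the $i$-th largest cluster $\mathcal M^n_{(i)}$ of the configuration in $\Lambda_n\cap\TT$.

\begin{cor}
For every $i$, the variable $n^{-91/48}|\mathcal M^n_{(i)}|$ converges in law.
\end{cor}

\begin{proof}
By \cite[Theorem 3.1]{CCK}, $|\mathcal M^n_{(i)}|/(n^2\pi^{1/n})$ converges in law. Now apply Theorem \ref{thm:arm}.
\end{proof}

\section{Further notation and preliminaries}\label{sec:prelim}

The mesh is $1$ unless it is specified. Constants $c,C$ are positive and may change from line to line, and $\|\cdot\|$ is total variation distance.

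Lattice domains are Jordan domains. For a Jordan domain $D$, we write $D^\eta$ for its inner approximation by a lattice domain of mesh $\eta$. The letter $\varphi$ denotes a conformal map from a domain $D$ onto the unit disc $\DD$, and its \emph{radius} is $r=r_D(\varphi^{-1}(0))$. Hyperbolic distances have curvature $-1$. We use Koebe's theorems freely, as well as the following form of Beurling's estimate: for connected $X\subset D$,
\begin{equation}\label{eq:beur}
\diam\varphi(X)\le C(\diam X/r)^{1/2}.
\end{equation}
Thus every hexagon has an image of diameter at most $Cr^{-1/2}$.

\subsection{Consequences of RSW}
An \emph{arm} is a monochromatic path of hexagons. Let $D_s$ be the lattice approximation of $B(0,s)$, and put $\pi(s)=p(D_s,0)$. We use the Harris and BK inequalities and the following standard facts \cite{No}.

An annulus of radii $1\le s<t$ is crossed by an arm with probability at most $C(s/t)^c$. It is crossed by a red arm with probability comparable to $\pi(t)/\pi(s)$, which is at least $c(s/t)^C$. Three arms of alternating colours cross a half-annulus of radii $s<t$ in a half-plane with probability at most $C(s/t)^2$. We need this last bound only as the mesh tends to zero, where it holds for every direction of the half-plane by conformal invariance. Finally, $\pi(s)=s^{-\lambda+o(1)}$ by \cite{LSW02}.

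For $w\in\partial\DD$ put $\mathsf A(w;s,t)=\{\zeta\in\DD:s<|\zeta-w|<t\}$. The argument for the next lemma is that of \cite{KeS}.

\begin{lemma}\label{lem:rsw}
Let $D$ be a lattice domain, let $\varphi$ have radius $r$, and let $Cr^{-1/2}\le s<t\le1$. The probability that the image of an arm crosses $\mathsf A(w;s,t)$ is at most $C(s/t)^c$.
\end{lemma}

\begin{proof}
Let $Q=\varphi^{-1}\mathsf A(w;s',Ms')$ with $M$ a large constant. Let $u>0$ be the infimum of the diameters of the curves in $Q$ that join its two sides on $\partial D$.

Suppose that a curve joining the other two sides has diameter less than $10u$. Every curve of the first kind meets it, and so has length at least $u$ inside a fixed disc of radius $12u$. The first family then has extremal length at least $1/(144\pi)$. This is false for large $M$, since the conjugate family has extremal length at least $\pi^{-1}\log M$.

Hence every curve of the second kind has diameter at least $10u$ and meets a fixed curve of diameter at most $2u$. It therefore crosses a fixed Euclidean annulus of radii $2u$ and $4u$. By RSW, or trivially if $u$ is bounded, $Q$ has no red crossing with probability at least $c$. By \eqref{eq:beur}, these events are independent for $s'=sM^{2j}$, $j\ge1$. The same applies to blue.
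\end{proof}

\subsection{Cardy's formula in rough domains}
Results close to the next one are proved in \cite{BCL,BR}. We give a proof because we need a bound that depends only on the radius.

\begin{prop}\label{prop:cardy}
Let $D$ be a lattice domain and let $\varphi$ have radius $r$. Divide $\partial D$ at four vertices into arcs whose images have length at least $1/10$. The probability of a red crossing between two opposite arcs differs from the value given by Cardy's formula by at most $Cr^{-c}$.
\end{prop}

We use the observable of Khristoforov and Smirnov \cite{KhS}. Let $u_1,u_2,u_3$ be boundary mid-edges in counterclockwise order, and let $\partial_j$ be the arc opposite to $u_j$. Let $\mathcal T$ be the triangle with vertices $\tau^j$, where $\tau=e^{2\pi i/3}$. There is a function $F$ from the remaining mid-edges to $\mathcal T$ with the following properties \cite[Lemma 2, Corollary 5 and the proof of Lemma 9]{KhS}.
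\begin{enumerate}[(F1)]
\item $\sum_kF(z_k)e_k=0$ for every triangle of $\TT$ in $D$, where the $e_k$ are its oriented sides and the $z_k$ their midpoints.
\item $F$ maps $\partial_j$ into the side opposite to $\tau^j$. For $u_4\in\partial_2$, the arcs $u_1u_2$ and $u_3u_4$ are joined by a red path with probability $(1-F(u_4))/(1-\tau)$.
\item If a set $X$ separates $z$ and $z'$ from $\partial_j$, then $|F(z)-F(z')|$ is at most $C$ times the probability of an arm from $\partial_j$ to the $10$-neighbourhood of $X$ within $D$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:cardy}]
Take for $u_1,\dots,u_4$ the midpoints of the extreme edges of the two arcs. Let $\Theta:\DD\to\mathcal T$ be the conformal map with $\Theta(\varphi(u_j))=\tau^j$ for $j\le3$. It is H\"older, with uniform constants. We must show that $F(u_4)=\Theta(\varphi(u_4))+O(r^{-c})$.

Extend $F$ to each hexagon by its value at a nearest mid-edge of that hexagon, and put $f=F\circ\varphi^{-1}$. By (F3), RSW and Lemma \ref{lem:rsw}, there is $\gamma\in(0,1)$ such that
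\begin{align}
|F(y)-F(y')|&\le C\Bigl(\frac{1+|y-y'|}{\dist(y,\partial D)}\Bigr)^\gamma&&\text{if }|y-y'|\le\tfrac12\dist(y,\partial D),\label{eq:H1}\\
\operatorname{osc}_{B(w,t)}f&\le Ct^\gamma&&\text{if }w\in\partial\DD,\ t\ge r^{-1/2}.\label{eq:H2}
\end{align}
Put $\kappa=r^{-\gamma/20}$ and $s=r^{1-\gamma/2}$. On $\varphi^{-1}((1-\kappa)\DD)$ the distance to $\partial D$ is at least $\ell:=c\kappa^2r\gg s$, and $|\varphi'|^{-1}\le Cr\kappa^{-3}$.

By (F1), $F$ has a discrete primitive $G$ on the sites, which we extend affinely to triangles. Within distance $s$ of the region just described, \eqref{eq:H1} gives $\partial G=F+O(\ell^{-\gamma})$ and $\bar\partial G=O(\ell^{-\gamma})$. Let $F_s$ be the convolution of $\partial G$ with a smooth bump of width $s$. Then $|F_s-F|\le C(s/\ell)^\gamma$ and $|\bar\partial F_s|\le C\ell^{-\gamma}/s$. Hence on $(1-\kappa)\DD$,
\[
|\bar\partial(F_s\circ\varphi^{-1})|\le Cr^{-\gamma/2}\kappa^{-5}=Cr^{-\gamma/4}.
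\]
Subtracting the Cauchy transform of this derivative, we get a holomorphic $g$ on $(1-\kappa)\DD$, continuous on the closure, with $|g-f|\le Cr^{-c}$.

Let $\Delta=g-\Theta$. The side opposite to $\tau^j$ has direction $i\tau^j$. By (F2) and \eqref{eq:H2}, at each point of the circle $|\zeta|=1-\kappa$, the value of $\Delta$ is within $Cr^{-c}$ of one of the lines $i\tau^j\mathbb R$. As $\Delta$ is bounded, $|\operatorname{Re}\Delta^3|\le t:=Cr^{-c}$ on this circle, and so inside it.

Put $\kappa'=2\kappa+\sqrt t$. On $(1-\kappa')\DD$ we have $|(\Delta^3)'|\le Ct/\kappa'\le C\sqrt t$. At $(1-\kappa')\varphi(u_1)$, the value of $f$ is within $Cr^{-c}$ of both sides that meet at $\tau$, so $\Delta=O(r^{-c})$ there. Therefore $\Delta=O(r^{-c})$ on $(1-\kappa')\DD$, and \eqref{eq:H2} finishes the proof.
\end{proof}

\subsection{Patterns and their scaling limit}\label{ssec:pat}
A \emph{state} $\st$ consists of a simply connected domain $D$, a boundary point $x$ called the \emph{tip}, a red boundary arc running counterclockwise from $x$, and a finite set $Z\subset D$ of marked points. The rest of the boundary is blue. Either arc may be empty, in which case the state is \emph{monochrome}. In a \emph{lattice state}, $D$ is a lattice domain, and $x$ and the endpoints of the arcs are \emph{corners}, that is, vertices that belong to only one hexagon of $D$. A marked point lying on an edge is assigned to a hexagon by a fixed rule.

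Given a colouring of $D$, the edges that separate the two colours form disjoint loops and, unless the state is monochrome, one chordal interface. A loop has the colour of its inner side. The \emph{pattern} is the pair $\Pi=(S,\cL)$ defined as follows.
\begin{itemize}
\item $S$ is the set of marked points on the red side of the chordal interface. It is $Z$ if the boundary is red, and $\emptyset$ if the boundary is blue.
\item $\cL$ is the set of pairs (colour, set of enclosed marked points), taken over the loops that enclose at least two marked points.
\end{itemize}
Let $P(\st)$ be the law of $\Pi$. We define
\[
\Phr(S,\cL)=\bigl(\emptyset,\ \cL\cup\{(\text{red},S)\}\bigr),
\]
where the new pair is omitted if $|S|<2$. This operation closes the chordal interface into a red loop. It satisfies $\Phr\circ\Phr=\Phr$, and it fixes patterns with $S=\emptyset$.

The pattern can also be read from the clusters of hexagons of $D$. The \emph{fill} of a cluster is its union with its \emph{holes}, the bounded components of its complement. A cluster is \emph{attached} if it has an edge on the arc of its own colour. The loops are the outer boundaries of the unattached clusters. The \emph{address} of $z$ is the nested list of clusters whose fill contains $z$, each marked as attached or not. We have $z\in S$ exactly when the outermost one is red and attached, or blue and unattached. Thus the addresses determine $\Pi$.

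We use the full scaling limit of Camia and Newman (\cite[Theorem 5]{CN06} and its proof, together with \cite{CN07}) in the following form. In $D^\eta$, for a Jordan domain $D$, the interfaces converge in law as oriented curves, and the limit is conformally invariant. For a monochrome boundary it is nested $\mathrm{CLE}_6$. Otherwise it is a chordal $\mathrm{SLE}_6$ with conditionally independent nested $\mathrm{CLE}_6$'s in the complementary components. Almost surely, a given point lies on none of the curves, and finitely many loops exceed a given diameter.

It follows that the law of the pattern converges to a conformally invariant law $P^0(\st)$. We define $P^0$ in all simply connected domains by conformal invariance. The description of the limit and the Markov property of SLE give the following.
\begin{enumerate}[(M)]
\item Stop the chordal $\mathrm{SLE}_6$ at a stopping time at which $Z$ lies in one complementary component, and no later than the disconnection of $Z$ from the target. Give this component the induced boundary colours. The conditional law of $\Pi$ is then $P^0$ of the resulting state.
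\end{enumerate}
We also recall that, up to the disconnection of an interior point from its target, chordal $\mathrm{SLE}_6$ is a time change of radial $\mathrm{SLE}_6$ aimed at that point \cite{LSW01}.

\section{Stability of patterns}\label{sec:stab}

In this section $w\in\partial\DD$, and the conditions on balls and half-annuli refer to images under $\varphi$.

\begin{lemma}\label{lem:local}
Let $Cr^{-1/2}\le t\le\rho/16$ and $\rho\le1$. Let $U$ be the set of hexagons that meet $B(w,t)$. Consider two coloured lattice states with the same $D$ and $Z$, which differ only in the colours of the hexagons of $U$ and of their boundary edges. Denote their patterns by $\Pi$ and $\Pi'$.
\begin{enumerate}[i)]
\item Suppose that no arm crosses $\mathsf A(w;4t,\rho/2)$. Then every $z\notin B(w,\rho)$ has the same address in both, and the clusters in this address avoid $U$.
\item Suppose that $Z\cap B(w,\rho)=\emptyset$, that the first boundary is blue in $B(w,\rho)$, and that $\mathsf A(w;4t,\rho/2)$ is not crossed by three arms with colours red, blue, red. If the boundary colours agree, then $\Pi=\Pi'$. If the first boundary is entirely blue and the second has a red arc on $U$, then $\Pi=\Phr(\Pi')$.
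\end{enumerate}
\end{lemma}

\begin{proof}
i) A cluster whose fill contains $z$ is not contained in $B(w,\rho)$. It therefore neither meets nor neighbours $U$, and so it is unaffected by the change.

ii) An even number of interface segments cross the half-annulus, and four of them would produce the excluded arms. If there are none, the interfaces that leave $B(w,\rho)$ are unaffected. If there are two and the boundary colours agree, then in both configurations the two segments are joined to each other within $B(w,\rho)$. So the interfaces that leave $B(w,\rho)$ correspond one to one and agree outside this ball. They split $Z$ in the same way, with the same colours on each side.

In the last case there is one more possibility: in the second configuration the two segments may be joined to the ends of the red arc. The chordal interface then agrees outside $B(w,\rho)$ with a red loop of the first configuration, and its red side corresponds to the inside of that loop. Otherwise the chordal interface stays in the ball and $S=\emptyset$. In both situations $\Pi=\Phr(\Pi')$.
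\end{proof}

\begin{lemma}\label{lem:cont}
Let $\st$ be a state in $\DD$. In i)--iii) assume that $Z\cap B(w,\rho)=\emptyset$.
\begin{enumerate}[i)]
\item A change of the boundary colours inside $B(w,t)$ changes $P^0$ by at most $C(t/\rho)^c$. In particular, if the red arc lies in $B(w,t)$, then $\Pi=\Phr(\Pi)$ outside probability $C(t/\rho)^c$. The same holds for lattice states if $t\ge Cr^{-1/2}$.
\item If $\st$ is blue and $\st'$ is obtained by colouring red an arc in $B(w,t)$, then $\|P^0(\st)-\Phr P^0(\st')\|\le C(t/\rho)^2$.
\item Let $\kappa\le\rho^{20}$. Let $u:\partial\DD\to[1-\kappa,1]$ be $1$-Lipschitz and equal to $1$ outside $B(w,\rho/2)$. Replace $\DD$ by $\tilde D=\{s\zeta:\zeta\in\partial\DD,\ 0\le s<u(\zeta)\}$, transporting the boundary colours radially. This changes $P^0$ by at most $C\kappa^c$.
\item Suppose that a marked point is at hyperbolic distance at least $t'$ from the others, where $t'\le1$. Moving it by hyperbolic distance $t$ changes $P^0$ by at most $C(t/t')^c$.
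\end{enumerate}
\end{lemma}

\begin{proof}
We argue on $\DD^\eta$ and let $\eta\to0$. Parts i) and ii) follow from Lemmas \ref{lem:local} and \ref{lem:rsw} and the three-arm bound. In iv), a cluster whose fill contains only one of the two positions meets the segment between them. Outside probability $C(t/t')^c$, all such clusters stay within distance $t'/2$. They then enclose no other marked point and are not outermost.

For iii), the pattern in $\tilde D^\eta$ is obtained from a configuration in $\DD^\eta$ by giving each hexagon outside $\tilde D^\eta$ the colour of the boundary point on the same ray. We make this change in angular sectors.

First recolour the sectors within angle $2\kappa^{1/10}$ of the endpoints of the arcs. By the argument for Lemma \ref{lem:local} i), this alters the pattern with probability at most $C(\kappa^{1/10}/\rho)^c$.

Then recolour the remaining $O(1/\kappa)$ sectors of width $\kappa$, one at a time. Consider one of them, on the blue arc, say. By Lemma \ref{lem:local} ii), the pattern changes only if the current configuration has arms red, blue, red from scale $C\kappa$ to scale $c\kappa^{1/10}$ around the sector. The recoloured hexagons in this half-annulus are blue and are joined radially to the boundary by other recoloured hexagons. So they are not on the red arms, and, away from the two ends of the half-annulus, they do not lie between them. The original configuration thus has three alternating arms across a slightly smaller half-annulus. The total probability is at most $C\kappa^{-1}\kappa^{9/5}$.
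\end{proof}

We \emph{merge} patterns on disjoint sets of points by taking unions in both coordinates.

\begin{lemma}\label{lem:split}
Suppose that $Z=Z_1\sqcup Z_2$, where the hyperbolic distance between $Z_1$ and $Z_2$ is at least $L$. Let $\st_i$ be the state $\st$ with marked set $Z_i$. Then $P^0(\st)$ is within $C|Z|^2e^{-cL}$ of the law of the merge of independent samples from $P^0(\st_1)$ and $P^0(\st_2)$. The same holds for $P$, if $\st$ is a lattice state with $r_D(z)\ge e^L$ for all $z\in Z$.
\end{lemma}

\begin{proof}
It suffices to treat lattice states and large $L$. For $z,z'$ in different groups, choose $\varphi$ with $\varphi(z)=0$ and $\varphi(z')>0$. Let $U(z,z')$ be the set of hexagons that meet $\varphi^{-1}B(1,e^{-L/3})$. It contains $z'$. If we map $D$ to the upper half-plane so that $z,z'$ go to $i,ie^{-L'}$ with $L'\ge L$, we see that $U(z,z')\cup U(z',z)$ covers $D$. Hence the sets
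\[
V_1=\bigcup_{z\in Z_1}\bigcap_{z'\in Z_2}U(z,z')^c,\qquad V_2=\bigcup_{z'\in Z_2}\bigcap_{z\in Z_1}U(z',z)^c
\]
are disjoint.

Fix $z\in Z_1$ and resample the complement of $V_1$ in $|Z_2|$ stages, each inside one set $U(z,z')$. Every intermediate configuration has the percolation law. By Lemmas \ref{lem:local} i) and \ref{lem:rsw}, each stage changes the address of $z$ with probability at most $Ce^{-cL}$. Do the same for $Z_2$, with independent new colours. The two resampled configurations are independent. Outside probability $C|Z|^2e^{-cL}$ they give the original addresses on $Z_1$ and on $Z_2$, respectively.

The same two lemmas show that, outside a comparable probability, no cluster in the address of $z$ meets $U(z,z')$. Then no loop encloses points of both groups.
\end{proof}

\section{The radial exploration}\label{sec:expl}

Fix a lattice state and a point $z_0\in D$ with $r_D(z_0)\ge n^{1/4}$, where $n$ is large. One step of the exploration towards $z_0$ goes as follows. Reveal the hexagon $h$ that contains the tip, and replace $D$ by the component $D'$ of $D\setminus h$ that contains $z_0$. Then $\partial D'=J\cup J^*$, where $J$ is an arc of $\partial D$ that avoids the tip and $J^*$ is an arc of $\partial h$. Keep the colours on $J$, and give $J^*$ the colour of $h$. The new tip is the clockwise end of $J^*$ if $h$ is red, and the counterclockwise end if $h$ is blue.

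The old red arc meets $J$ in an initial segment, and both ends of $J^*$ are corners of $D'$. So we get a lattice state again. Note that the sequence of domains and tips does not depend on the boundary colours.

Suppose that $Z\subset D'$, and let $\Pi'$ be the pattern in the new state. If the old state is not monochrome, then $h$ is attached, the loops around marked points are unchanged, and the new chordal interface, if any, is a part of the old one. So $\Pi=\Pi'$. If the old state is blue and $h$ is red, the new chordal interface is part of the outer boundary of the cluster of $h$, so $\Pi=\Phr(\Pi')$. This identity also holds when the state and $h$ are both blue. We obtain the following.

\begin{lemma}\label{lem:markov}
Consider a run of steps in which no marked point is removed and the blue arc is never empty. Then $\Phr(\Pi)$ is constant along the run. If the red arc is never empty either, then $\Pi$ is constant.
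\end{lemma}

Let $D_k$ be the domain after $k$ steps, and let $\varphi_k:D_k\to\DD$ satisfy $\varphi_k(z_0)=0$ and $\varphi_k'(z_0)>0$. Put
\[
t_k=\log\frac{r_{D_0}(z_0)}{r_{D_k}(z_0)},\qquad s_k=t_{k+1}-t_k,\qquad f_k=\varphi_k\circ\varphi_{k+1}^{-1}.
\]
The image of the red arc consists of the angles in $[W_k,Y_k]$, where $W_k$ corresponds to the tip. Let $\theta_k=Y_k-W_k$. We only consider times with $t_k\le3$, and we put $\ve_0=Cn^{-1/8}$.

\begin{lemma}\label{lem:step}
The angles can be lifted so that the following hold.
\begin{enumerate}[i)]
\item $s_k\le\ve_0^2$ and $|W_{k+1}-W_k|\le\ve_0$. There is a measure $m_k$ of mass $s_k$, on an interval $[\alpha^-,\alpha^+]\ni W_k$ of length at most $\ve_0$, such that
\begin{equation}\label{eq:herg}
f_k(\zeta)=\zeta\exp\Bigl(-\int\frac{e^{i\beta}+\zeta}{e^{i\beta}-\zeta}\,m_k(d\beta)\Bigr).
\end{equation}
\item A point of $\overline\DD$ at distance $t\ge C\ve_0$ from $e^{iW_k}$ is not removed, and $f_k^{-1}$ moves it by at most $Cs_k/t$. If it is a boundary point of angle $\alpha$, this angle increases by $s_k\cot\frac12(\alpha-W_k+O(\ve_0))$.
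\item If $\theta_k\le3\pi/2$, then $|Y_{k+1}-Y_k|\le C\ve_0$ and $Y_{k+1}-Y_k\ge s_k\cot\frac12(\theta_k+C\ve_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[\alpha^-,\alpha^+]$ be the angles of $\varphi_{k+1}(J^*)$. The positive harmonic function $-\log|f_k(\zeta)/\zeta|$ equals $s_k$ at $0$ and vanishes on the rest of the circle. By \eqref{eq:beur}, the length of the interval and the values of the function on it are at most $Cn^{-1/8}$. This gives \eqref{eq:herg} and the bound on $s_k$.

A point of $J$ with new angle $\alpha'\in(\alpha^+,\alpha^-+2\pi)$ has old angle
\begin{equation}\label{eq:angle}
\alpha=\alpha'-\int\cot\tfrac12(\alpha'-\beta)\,m_k(d\beta).
\end{equation}
The integral is positive just to the right of $\alpha^+$ and negative just to the left of $\alpha^-+2\pi$. Hence the old angles of $\partial D_k\setminus J$ form a subinterval $[\alpha_0^-,\alpha_0^+]$ of $[\alpha^-,\alpha^+]$. It contains $W_k$, and $W_{k+1}\in\{\alpha^-,\alpha^+\}$. This proves i).

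By \eqref{eq:herg}, $f_k$ moves a point at distance $t\ge\ve_0$ from $\varphi_{k+1}(J^*)$ by at most $Cs_k/t\le C\ve_0$. So it maps the $\ve_0$-neighbourhood of this arc into $B(e^{iW_k},C\ve_0)$, and its image covers the complement of that ball. Together with \eqref{eq:angle}, this gives ii). It also gives iii) when the far end of the red arc lies in $J$. Otherwise $W_k\le Y_k\le\alpha_0^+$ and $Y_{k+1}=\alpha^+$. Letting $\alpha'\downarrow\alpha^+$ in \eqref{eq:angle} shows that $\alpha^+-\alpha_0^+\ge s_k\cot(\ve_0/2)$.
\end{proof}

Put $W(t)=W_k$ for $t_k\le t<t_{k+1}$.

\begin{prop}\label{prop:bm}
There are $t_*>0$ and $c_0\in(0,1/8)$ such that, for large $n$, the exploration can be coupled with a standard Brownian motion $\mathsf B$ so that, outside probability $n^{-c_0}$,
\[
\sup_{t\le t_*}|W(t)-W_0-\mathsf B(6t)|\le n^{-c_0}.
\]
\end{prop}

\begin{proof}
Let $\delta=n^{-c}$, with $c$ so small that $\delta^3$ exceeds both $\ve_0$ and the error in Proposition \ref{prop:cardy}. Cut the exploration into blocks. A block ends as soon as $t$ has increased by $\delta^2$ or $W$ has moved by $\delta$. Its increments $s$ and $\xi$ satisfy $s\le2\delta^2$, $|\xi|\le2\delta$ and $s+\xi^2\ge\delta^2$. We claim that, conditionally on the past,
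\begin{equation}\label{eq:mom}
\EE\xi=O(\delta^3),\qquad\EE\xi^2=6\,\EE s+O(\delta^3).
\end{equation}

Let $W$ be the angle of the tip at the start of the block. Choose boundary vertices at angles $\alpha_1<\alpha_2<\alpha_3$, with the vector $(\alpha_i-W)_i$ within $\ve_0$ of $(\pi/2,\pi,3\pi/2)$ or of $(\pi/2,3\pi/4,\pi)$. During the block, the probability of a red crossing from the arc between the tip and the first vertex to the arc between the other two is a martingale. By Lemma \ref{lem:step} ii), $\alpha_i$ increases by $sq_i+O(\delta^3)$, where $q_i=\cot\frac12(\alpha_i-W)$.

Let $G(W,\alpha_1,\alpha_2,\alpha_3)$ be Cardy's function. Proposition \ref{prop:cardy} and Taylor's formula give
\[
\EE\xi\,\partial_WG+\tfrac12\EE\xi^2\,\partial_W^2G+\EE s\sum_iq_i\partial_{\alpha_i}G=O(\delta^3).
\]
By the Schwarz--Christoffel formula, $\partial_WG$ is a nonzero multiple, independent of $W$, of $\prod_i\sin^{-2/3}\frac12(\alpha_i-W)$. Hence $3\partial^2_WG=(\sum_iq_i)\partial_WG$.

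By M\"obius invariance, $v(W)\partial_WG+\sum_iv(\alpha_i)\partial_{\alpha_i}G=0$ whenever $v$ is a combination of $1$, $\cos$ and $\sin$. In the variable $q=\cot\frac12(\alpha-W)$, one such function is $v=q-\prod_i(q-q_i)/(1+q^2)$. It has $v(\alpha_i)=q_i$ and $v(W)=\sum_iq_i$. Thus $\sum_iq_i\partial_{\alpha_i}G=-3\partial^2_WG$, and
\[
\EE\xi+\tfrac16(\EE\xi^2-6\,\EE s)\sum_iq_i=O(\delta^3).
\]
The sum $\sum_iq_i$ is close to $0$ for our first choice of points and close to $\sqrt2$ for the second. This proves \eqref{eq:mom}, and also that $\EE s\ge c\delta^2$.

Consider the first $\lfloor\delta^{-2}\rfloor$ blocks. Their total time is at most $2$. By Chebyshev's inequality, it exceeds a constant $t_*$ outside probability $C\delta^2$. Subtract the conditional means from the increments $\xi$; this changes the partial sums by $O(\delta)$. Skorokhod's theorem embeds the resulting martingale as $\mathsf B(T_j)$, where, conditionally on the past, $T_j-T_{j-1}$ has mean $\EE\xi^2+O(\delta^6)$ and second moment $O(\delta^4)$.

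By \eqref{eq:mom} and Doob's inequality, outside probability $C\delta$, every $T_j$ is within $\delta^{1/2}$ of six times the value of $t$ at the end of block $j$. The Brownian modulus of continuity now bounds the supremum in the statement by $C\delta^{1/5}$, outside probability $C\delta$.
\end{proof}

\section{Convergence of patterns}\label{sec:conv}

For a lattice state, put $\err(\st)=\|P(\st)-P^0(\st)\|$. The precise version of Theorem \ref{thm:loops} is the following.

\begin{thm}\label{thm:strong}
There is $a>0$ such that $\err(\st)\le Cn^{-a}$ for every lattice state with $|Z|\le n^a$ in which $n^{1/2}\le r_D(z)\le n$ and $|z-z'|\ge n^{1/2}$ for all distinct marked points $z,z'$.
\end{thm}

The replacement step is the next proposition. It is essential that $c_1$ does not depend on $b$, and that the coefficient of $\err(\st')$ is one.

\begin{prop}\label{prop:replace}
There are $b_0,c_1>0$ with the following property. Let $0<b\le b_0$, let $n$ be large, and put $\rho=n^{-b}$. Let $\st$ be a lattice state and let $z_0\in Z$ satisfy $r_D(z_0)\ge n^{1/4}$. Suppose that $\varphi_0(Z)$ avoids $B(w,\rho)$, where $w=e^{iW_0}$. Explore towards $z_0$ until $t_k\ge\rho^4$, and call the final state $\st'$. Let $\mathcal G$ be the event that $|W_k-W_0|\le2\rho^{3/2}$ throughout.

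On $\mathcal G$, no marked point is removed, and the conformal radii of the marked points decrease by at most a constant factor. Moreover,
\[
\err(\st)\le\EE[\err(\st');\mathcal G]+n^{-c_1}.
\]
If $|Z|=1$, we may add to $\mathcal G$ the condition that no state along the way is monochrome.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:strong} given Proposition \ref{prop:replace}]
Fix $b\le\min(b_0,c_1/5,1/10)$. Put $\rho=n^{-b}$, $L=\frac b3\log n$ and $N=|Z|\le n^{b/3}$. We bound $\err$ by applying the following three rules repeatedly. Every state to which a rule is applied will have radii at least $n^{1/3}$ at its marked points.

\emph{Splitting.} If the marked set has two parts at hyperbolic distance at least $L$, Lemma \ref{lem:split} gives $\err(\st)\le\err(\st_1)+\err(\st_2)+CN^2e^{-cL}$.

\emph{Exploring.} Suppose that there are at least two marked points and no such partition. Then any two are joined by a chain of marked points with steps of hyperbolic length less than $L$. By Koebe's growth theorem, every marked point has radius at least $e^{-2L}n^{1/2}$.

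Map the domain to the upper half-plane with the tip at infinity. Let $z_0$ be a highest marked point, and normalize its image to be $i$. A step of a chain then has Euclidean length at most $e^{L/2}$. So all marked points lie within $Ne^{L/2}$ of $i$. In the disc they are at distance at least $1/(Ne^{L/2})\ge\rho$ from the tip. We can therefore apply Proposition \ref{prop:replace}. On $\mathcal G$, the new radii are at least $ce^{-2L}n^{1/2}\ge n^{1/3}$.

\emph{A single point.} If only one point $z$ is marked, apply the last assertion of the proposition repeatedly, until the radius at $z$ falls below $n^{1/4}$. What remains is at most the probability that this happens before any state is monochrome. On that event every revealed hexagon is attached. So an arm joins $B(z,Cn^{1/4})$ to a boundary at distance at least $n^{1/3}/4$ from $z$. This has probability at most $Cn^{-c}$.

There are at most $N$ splittings and $N$ single points. Radii never increase, and each use of the proposition decreases $\log r_D(z_0)$ by at least $\rho^4$. So it is used at most $N(1+\rho^{-4}\log n)$ times in all. Therefore
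\[
\err(\st)\le CN^3n^{-cb}+CNn^{4b-c_1}\log n+CNn^{-c},
\]
which is at most $Cn^{-a}$ if $N\le n^a$ and $a$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:replace}]
Reflecting and exchanging the colours if necessary, we assume that $\theta_0\le\pi$. Put $\kappa_0=2n^{-c_0}$ and $\kappa=\kappa_0^{1/8}$. Choose $b_0$ so that $2\kappa\le(\rho/2)^{20}$ for large $n$. We call a quantity \emph{small} if it is $O(\kappa^c)$ with $c$ independent of $b$.

On $\mathcal G$, Lemma \ref{lem:step} ii) shows that points of $\overline\DD$ at distance at least $\rho/100$ from $w$ are never removed, and move by $O(\rho^3)$ in total. So the marked points stay outside $B(w,0.9\rho)$. Each of them also keeps a hyperbolic ball of fixed radius inside the final domain, which gives the claim on radii. The blue arc is never empty.

\emph{Step 1: the continuum exploration.}
Take from Proposition \ref{prop:bm} the joint law of $\mathsf B$ and of the exploration up to our stopping time. Sample the unexplored colours independently. Let $g_t$ be the radial Loewner chain driven by $V(t)=W_0+\mathsf B(6t)$. Stop it at time $\rho^4$, or earlier if $|V-W_0|$ reaches $\rho^{3/2}$. Let $\mathcal G'$ be the event that it is not stopped early and that the coupling succeeds. Then $\mathcal G'\subset\mathcal G$, and the complement of $\mathcal G'$ has small probability.

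Let $Y^0$ start at $Y_0$, solve $dY^0=\cot\frac12(Y^0-V)\,dt$, and jump up by $\kappa_0$ whenever it meets $V$. Let $\st^0_t$ be the state in $\DD$ with red arc $[V(t),Y^0(t)]$ and marked points $g_t(\varphi_0(Z))$. Write $\st^0$ for its final value. By (M), $P^0(\st_t^0)$ is a martingale between jumps.

Put $\Psi=\Phr$ if $Y^0-V\le5\kappa_0$ at some time, and let $\Psi$ be the identity otherwise. At the first such time, applying $\Phr$ changes $P^0(\st^0_t)$ by a small amount, by Lemma \ref{lem:cont} i). There are at most $1+\rho/\kappa_0$ jumps. By Lemma \ref{lem:cont} ii), each changes $\Phr P^0(\st_t^0)$ by at most $C(\kappa_0/\rho)^2$. Hence
\begin{equation}\label{eq:A}
\bigl\|P^0(\st)-\EE[\Psi P^0(\st^0)]\bigr\|\quad\text{is small.}
\end{equation}

\emph{Step 2: the ends of the red arcs.}
We work on $\mathcal G'$. If $\theta_0\ge\rho/3$, then the far end of the red arc is never removed in either model, and $\Psi$ is the identity.

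Suppose that $\theta_0<\rho/3$. Both far ends stay behind the image of the boundary point of initial angle $W_0+\rho/3$, so they stay below $W_0+\rho/2$. Interpolate $Y_k$ linearly between the times $t_k$. By Lemma \ref{lem:step}, each of the two functions $y\in\{Y,Y^0\}$ satisfies $y>V-\kappa_0$ and
\[
y'\ge\cot\tfrac12(y-V+\kappa_0),\qquad\quad y'\le\cot\tfrac12(y-V-\kappa_0)\ \text{ when }y-V>\kappa_0 ,
\]
apart from the jumps of $Y^0$. If one of them exceeds the other by more than $2\kappa_0$, then the larger does not jump and is no faster than the smaller. So $|Y-Y^0|\le3\kappa_0$ throughout.

If $\Psi$ is the identity, the lattice red arc is therefore never empty. Lemma \ref{lem:markov} then gives $\Pi=\Pi'$, where $\Pi'$ is the pattern in $\st'$. If $\Psi=\Phr$, then $\theta_k\le10\kappa_0$ for some $k$. At the first such $k$, which is a stopping time of the lattice exploration, the pattern still equals $\Pi$. By Lemma \ref{lem:cont} i), it is fixed by $\Phr$ outside an event of small probability. Lemma \ref{lem:markov} then gives $\Pi=\Phr(\Pi')$. Given the exploration and $\mathsf B$, the law of $\Pi'$ is $P(\st')$. Therefore
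\begin{equation}\label{eq:B}
\bigl\|P(\st)-\EE[\Psi P(\st');\mathcal G']\bigr\|\quad\text{is small.}
\end{equation}

\emph{Step 3: the conformal maps.}
We still work on $\mathcal G'$. Let $f$ be the composition of the maps $f_k$, and let $\tilde f=g_{\rho^4}^{-1}$. Write $\tilde f$ as the composition of the backward Loewner maps $\tilde f_k$ of the intervals $[t_k,t_{k+1}]$, the last one being truncated. At distance at least $\kappa/4$ from $e^{iW_k}$, both $f_k(\zeta)$ and $\tilde f_k(\zeta)$ equal
\[
\zeta-s_k\zeta\,\frac{e^{iW_k}+\zeta}{e^{iW_k}-\zeta}+O(s_k\kappa_0\kappa^{-2}).
\]
The truncation adds one further error $O(\ve_0^2/\kappa)$.

All these maps decrease $|\zeta|$ and contract the hyperbolic metric. Telescoping in that metric gives
\[
|f-\tilde f|\le C\kappa_0\kappa^{-3}=C\kappa^5\qquad\text{on }\{|\zeta|\le1-\kappa/4\}.
\]
Outside $B(w,\rho/32)$, the maps extend by reflection across the circle and are locally $(1+Cs_k\rho^{-2})$-Lipschitz. So the same bound holds there. We have $|\tilde f'|\ge c\kappa$ on both regions. By Koebe's theorem, $H=\tilde f^{-1}\circ f$ is defined and satisfies $|H(\zeta)-\zeta|\le\kappa^3$ on
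\[
\{|\zeta|\le1-\kappa/2\}\cup\bigl(\overline\DD\setminus B(w,\rho/16)\bigr).
\]
It maps the part of the circle in this set into the circle. It sends the marked points of $\st'$, viewed in $\DD$, exactly to those of $\st^0$.

\emph{Step 4: a common subdomain.}
Let $u=1-\kappa$ within angle $\rho/8$ of $w$, let $u=1$ beyond angle $\rho/5$, and interpolate linearly. Define $\tilde D$ as in Lemma \ref{lem:cont} iii). By reflection and Cauchy's estimate, $|H'-1|\le C\kappa^2$ on $\partial\tilde D$. So $H(\tilde D)$ is a domain of the same type, with $2\kappa$ in place of $\kappa$.

Start from $\st'$, viewed in $\DD$. Pass to $\tilde D$, then to $H(\tilde D)$, and then back to $\DD$. By Lemma \ref{lem:cont} iii) and conformal invariance, $P^0$ changes by a small amount. The resulting state has the same marked points as $\st^0$, and its tip is within $C\kappa$ of that of $\st^0$. If $\theta_0\ge\rho/3$, the far ends of the red arcs coincide, since both are images of the original one. Otherwise they lie in $B(w,0.6\rho)$ and differ by at most $C\kappa$, by Step 2. By Lemma \ref{lem:cont} i),
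\begin{equation}\label{eq:C}
\|P^0(\st')-P^0(\st^0)\|\quad\text{is small on }\mathcal G'.
\end{equation}

Since $\Psi$ contracts total variation, \eqref{eq:A}, \eqref{eq:B} and \eqref{eq:C} prove the inequality. Finally, let $|Z|=1$. If a monochrome state occurs on $\mathcal G'$, then $\Psi=\Phr$, and this map is constant. So $\Psi P(\st')=\Psi P^0(\st^0)$, and the term $\err(\st')$ is not needed.
\end{proof}

\begin{cor}\label{cor:fixed}
There is $a'\in(0,1/2)$ with the following property. Let $D$ be a disc or a square of diameter at most $20$, with monochrome boundary. Suppose that the points of $Z$ are at distance at least $\eta^{a'}$ from each other and from $\partial D$. Then the law of the pattern in $D^\eta$ is within $C\eta^{a'}$ of $P^0(D,Z)$.
\end{cor}

\begin{proof}
Put $\ve=\eta^{a'}$, so that $|Z|\le C\ve^{-2}$. By Theorem \ref{thm:strong}, it is enough to compare $P^0(D^\eta,Z)$ with $P^0(D,Z)$. Let $\varphi$ send the centre of $D$ to $0$. By \eqref{eq:beur}, $\varphi(D^\eta)$ contains $(1-t)\DD$ with $t=C(\eta/\ve)^{1/2}$. Its normalized Riemann map $\psi$ thus satisfies $0\le\log|\psi(\zeta)/\zeta|\le Ct$, and hence $|\psi(\zeta)-\zeta|\le Ct/(1-|\zeta|)$.

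The marked points have $1-|\varphi(z)|\ge c\ve^2$, and their hyperbolic distances are at least $c\ve$. So $\psi$ moves each of them by hyperbolic distance at most $Ct\ve^{-4}$. Apply Lemma \ref{lem:cont} iv) to each point and take $a'$ small.
\end{proof}

\section{The one-arm probability}\label{sec:arm}

Let $z\in Z$, and let $m$ be the distance from $z$ to $Z\setminus\{z\}$, which we assume to be large. For a lattice domain $D$ with red boundary, let $E_z(D)$ be the event that no loop encloses $z$ together with another point of $Z$. Equivalently, no blue cluster has both in its fill, so this event is increasing. It has three further properties.
\begin{enumerate}[(E1)]
\item It implies that a red path joins $\partial D$ to $B(z,m+2)$.
\item It holds if the hexagon of $z$, or a red circuit around $z$ in $B(z,m/2)$, is joined to $\partial D$ by a red path.
\item If a red circuit $\Gamma$ around $B(z,2m)$ is joined to $\partial D$ by a red path, then it is equivalent to $E_z(D_\Gamma)$, where $D_\Gamma$ is the domain around $z$ inside $\Gamma$.
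\end{enumerate}

\begin{lemma}\label{lem:ratio}
Put $q(D)=p(D,z)/\PP(E_z(D))$, where $z$ is identified with its hexagon. If $D$ and $D'$ contain $B(z,R)$ and $R\ge4m$, then
\[
q(D)\asymp\pi(m),\qquad q(D)/q(D')=1+O((m/R)^c).
\]
\end{lemma}

\begin{proof}
By (E2), $q(D)=\PP(z\leftrightarrow\partial D\mid E_z(D))$. By (E1), the event $E_z(D)$, a red arm from $z$ to distance $2m$ and a red circuit between the radii $m+2$ and $2m$ together connect $z$ to $\partial D$. The Harris inequality gives $q(D)\ge c\pi(m)$.

Next condition on any colouring outside $B(z,2m)$. Let $X$ be the event that a red path joins $\partial D$ to $B(z,m/8)$. Then $z\leftrightarrow\partial D$ has probability at most $C\pi(m)\PP(X)$. By (E2), RSW and the Harris inequality, $E_z(D)$ has probability at least $c\PP(X)$. So
\begin{equation}\label{eq:up}
\PP\bigl(z\leftrightarrow\partial D\mid E_z(D),\text{ colours outside }B(z,2m)\bigr)\le C\pi(m).
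\end{equation}

Now sample an unconditioned configuration $\omega$, and configurations conditioned on $E_z(D)$ and on $E_z(D')$, one hexagon at a time and with common uniform variables. By the Harris inequality, a hexagon that is red in $\omega$ is red in the other two. Search from outside for the outermost red circuit $\Gamma$ of $\omega$ between the radii $2m$ and $R$, and sample everything outside $D_\Gamma$.

If $\Gamma$ exists, then by (E1) and (E3) the conditional probability that $z$ is joined to the boundary is $q(D_\Gamma)$ in both conditioned configurations. If it does not, which has probability at most $C(m/R)^c$, we use \eqref{eq:up}. Hence $|q(D)-q(D')|\le C(m/R)^c\pi(m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arm}]
Let $h(t)$ be the probability that no loop of $\mathrm{CLE}_6$ in $\DD$ encloses both $0$ and $t$. Fix a small $b>0$. Take $n$ large, $m\in[\frac12n^{1-b},2n^{1-b}]$ and $Z=\{0,m\}$. For $s\in[n/2,4n]$, Corollary \ref{cor:fixed} gives $\PP(E_0(D_s))=h(m/s)+O(n^{-a'})$. By (E2) and RSW, this probability is at least $cn^{-Cb}$. If $b$ is small enough, Lemma \ref{lem:ratio} yields
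\begin{equation}\label{eq:fact}
\pi(s)=q_{m,n}\,h(m/s)\,(1+O(n^{-c})),\qquad s\in[n/2,4n],
\end{equation}
with $q_{m,n}$ independent of $s$.

Put $g_s(t)=\log\pi(ts)-\log\pi(s)$ for $t\in[1,2]$. Let $s,s'\in[n,2n]$. Use \eqref{eq:fact} with $m=n^{1-b}$ for $s$ and $ts$, and with $m=n^{1-b}s'/s$ for $s'$ and $ts'$. The values of $h$ agree, so $|g_s(t)-g_{s'}(t)|\le Cn^{-c}$. Summing over dyadic scales, we find a function $g$ such that $g_s(t)=g(t)+O(s^{-c})$, uniformly in $t$.

The function $g$ is monotone, and $g(tt')=g(t)+g(t')$ when $tt'\le2$. So it is a multiple of $\log t$, and $g(t)=-\lambda\log t$ by \cite{LSW02}. Thus $\log(s^\lambda\pi(s))$ varies by $O(s^{-c})$ on $[s,2s]$. Summing again gives
\[
\pi(s)=Ks^{-\lambda}(1+O(s^{-c}))\qquad\text{with }K\in(0,\infty).
\]

Now let $D$ be any lattice domain with $n=r_D(0)$ large, and let $m=n^{1-b}$. Define $s$ by $m/s=|\varphi(m)|$, where $\varphi(0)=0$. By Koebe's theorem, $s=n(1+O(n^{-b}))$. Theorem \ref{thm:strong} gives $\PP(E_0(D))=h(m/s)+O(n^{-a})$. Lemma \ref{lem:ratio} then gives $p(D,0)=\pi(s)(1+O(n^{-c}))$, which is the first claim. The second follows by comparison with lattice approximations of the squares $\Lambda_{1/\eta\pm C}$.
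\end{proof}

In particular, a red arm crosses an annulus of radii $1\le s<t$ with probability at most $C(s/t)^\lambda$.

\section{Approximations of large clusters and their measures}\label{sec:approx}

We now use mesh $\eta$. Let $\ve$ be small with $\ve\ge2\eta^{a'}$. We work in the lattice approximation of $\Lambda_4$ with blue boundary, and we mark the points of $Z=\ve\mathbb Z^2\cap\Lambda_3$.

For a red cluster $\cC$, let $Z(\cC)$ be the set of marked points in its fill that do not share a hole of $\cC$ with another marked point. Every $z\in Z(\cC)$ is within $2\ve$ of $\cC$, because $\cC$ meets the segment from $z$ to a neighbouring marked point. If $Z(\cC)\neq\emptyset$ and the fill of $\cC$ contains a set $T$ of at least two marked points and no others, then
\begin{equation}\label{eq:class}
Z(\cC)=T\setminus\bigcup\{T'\subsetneq T:\ T'\text{ appears in }\cL\}.
\end{equation}

\begin{lemma}\label{lem:dense}
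Let $C\ve\le\rho\le1/10$. Outside probability $C\rho^{-2}e^{-c\rho/\ve}$, for every red cluster $\cC$ of diameter at least $\rho$, every point of $\cC\cap\Lambda_2$ is within $\rho$ of $Z(\cC)$.
\end{lemma}

\begin{proof}
Within distance $\rho/2$ of such a point, $\cC$ joins the long sides of one of $O(\rho^{-2})$ fixed rectangles with sides $\rho/16$ and $\rho/4$. Consider one rectangle, with vertical long sides, say. Let $\gamma_1$ be its lowest red crossing, and let $\gamma_{j+1}$ be the lowest one strictly above $\gamma_j$. Every red crossing meets some $\gamma_j$. By RSW and BK, the expected number of the $\gamma_j$ is bounded.

Condition on $\gamma_j$ and on the part of the rectangle below it. Choose $c\rho/\ve$ vertical strips of width $10\ve$, at distance at least $1000\ve$ from each other and from the long sides. In each strip, let $y$ be a highest point of $\gamma_j$. Let $z$ be a marked point near the middle of the strip and about $5\ve$ higher than $y$. The disc $B(z,\ve)$ is unexplored.

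Replace the explored colours by independent ones. With probability at least $c$, independently for the different strips, the new configuration has within $B(y,100\ve)$ a red circuit around $z$ in $B(z,\ve/2)$, joined by a red path to a red circuit around $B(y,50\ve)$. The larger circuit meets $\gamma_j$, and a path from the smaller circuit within this disc can enter the explored region only through $\gamma_j$. So in the original configuration the smaller circuit belongs to the cluster $\cC$ of $\gamma_j$. Then $z\in Z(\cC)$. All strips fail with probability at most $e^{-c\rho/\ve}$.
\end{proof}

\begin{lemma}\label{lem:meas}
There are $c_2\in(0,1/8)$ and numbers $\beta_\ve$, independent of $\eta$, such that the following holds with $\rho=\ve^{c_2}$. Outside probability $C\rho$, every red cluster $\cC\subset\Lambda_2$ of diameter at least $\rho$ satisfies
\[
d_P(\mu^\eta_\cC,\nu_\cC)\le2\rho,\qquad\text{where }\nu_\cC=\beta_\ve\sum_{z\in Z(\cC)}\delta_z .
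\]
\end{lemma}

\begin{proof}
\emph{Step 1: the choice of $\beta_\ve$.}
Let $z\in Z\cap\Lambda_{5/2}$. Let $Q_z$ be the square centred at $z$ with half-side $(\lceil\ve^{-1/2}\rceil+\frac12)\ve$. By Corollary \ref{cor:fixed}, $\PP(E_z(Q_z^\eta))=h_\ve+O(\ve)$, where $h_\ve$ depends only on $\ve$. By Lemma \ref{lem:ratio} and Theorem \ref{thm:arm}, $h_\ve\asymp\ve^{\lambda/2}$.

The same two results compare $Q_z^\eta$ with any lattice domain $D\supset B(z,\sqrt\ve)$, and give
\[
\PP(E_z(D))=b_\ve\,\ve^\lambda r_D(z)^{-\lambda}(1+O(\ve^c)),
\]
where $b_\ve\asymp1$ depends only on $\ve$. Call the square of side $\ve$ centred at $z$ the \emph{cell} of $z$. It contains $\frac2{\sqrt3}(\ve/\eta)^2(1+O(\ve))$ sites. Put $\beta_\ve=2K\ve^d/(\sqrt3\,b_\ve)$. Theorem \ref{thm:arm} and Koebe's theorem then give
\begin{equation}\label{eq:mean}
\eta^d\sum_{x\text{ in the cell of }z}p(D,x)=\beta_\ve\,\PP(E_z(D))\,(1+O(\ve^c)).
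\end{equation}

\emph{Step 2: a conditionally independent decomposition.}
Take a square grid of side $\sigma\asymp\ve^{1/4}$ that refines a grid of side $\rho$. Reveal the hexagons that meet the lines of the finer grid, the blue clusters of these hexagons, and all neighbours of these clusters. Let $\cF$ be the resulting $\sigma$-field.

The unrevealed components $D_i$ in $\Lambda_3$ are lattice domains, each inside one $\sigma$-square. Given $\cF$, they carry independent percolation configurations. The hexagons that surround $D_i$ are red and connected, so they belong to one red cluster $\cC_i$. A red path through $D_i$ can be rerouted along them. Hence the partition of the revealed red hexagons into clusters is $\cF$-measurable.

Call a red cluster \emph{large} if its revealed part lies in $\Lambda_2$ and has diameter at least $\rho/2$. All clusters in the statement are large. Call a marked point $z$, and its cell, \emph{deep} if $B(z,\sqrt\ve)$ meets no revealed hexagon. A deep point $z\in D_i$ can belong to $Z(\cC)$, for a large $\cC$, only if $\cC=\cC_i$. In that case it does so exactly on the event $E_z(D_i)$.

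Let $X_i$ be $\eta^d$ times the number of sites in deep cells of $D_i$ that are joined to $\partial D_i$ by a red path. Let $X_i'$ be $\beta_\ve$ times the number of deep points $z\in D_i$ for which $E_z(D_i)$ holds. For a large cluster $\cC$ and a $\rho$-square $R$, the deep cells contribute
\[
\sum_{i:\ \cC_i=\cC,\ D_i\subset R}(X_i-X_i')
\]
to $\mu^\eta_\cC(R)-\nu_\cC(R)$.

\emph{Step 3: first moments.}
A site of a large cluster has a red arm to distance $\rho/8$. A point of $Z(\cC)$ has one that starts within distance $2\ve$. So the expected total mass of the large clusters is at most $C\rho^{-\lambda}$, both for $\mu^\eta$ and for $\nu$.

A fraction $O(\ve^{1/8})$ of the cells lie within $\ve^{3/8}$ of the grid lines. Any other cell that is not deep is surrounded by an annulus of radii $2\sqrt\ve$ and $\ve^{3/8}/2$ which is crossed by a blue arm. By the Harris inequality, this is negatively correlated with the red arm. Hence the expected mass of the large clusters outside deep cells is at most $C\rho^{-\lambda}\ve^c$, for both measures. By \eqref{eq:mean}, we also have
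\[
\EE\sum_{i:\ \cC_i\text{ large}}\bigl|\EE[X_i-X_i'\mid\cF]\bigr|\le C\rho^{-\lambda}\ve^c.
\]

\emph{Step 4: second moments.}
Two distinct sites $x,y$ of one $\sigma$-square both belong to large clusters with probability at most $C(\eta/|x-y|)^{2\lambda}$. For marked points the same bound holds with $\ve$ in place of $\eta$. Summing over pairs, including the diagonal, and then over the $O(\sigma^{-2})$ squares gives
\[
\EE\sum_{i:\ \cC_i\text{ large}}\bigl(X_i^2+X_i'^2\bigr)\le C\sigma^{2-2\lambda}.
\]
By conditional independence, this also bounds the expected sum, over $\cC$ and $R$, of the conditional variances of the sums in Step 2. There are $O(\rho^{-2})$ squares $R$. The Cauchy--Schwarz inequality and Step 3 give
\[
\EE\max_{\cC\text{ large}}\sum_R|\mu^\eta_\cC(R)-\nu_\cC(R)|\le C\rho^{-\lambda}\ve^c+C\rho^{-1}\sigma^{1-\lambda}.
\]
Here $c$ does not depend on $c_2$, so the right side is at most $C\rho^2$ if $c_2$ is small. By Markov's inequality, the maximum is at most $\rho$ outside probability $C\rho$. This implies the bound on $d_P$.
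\end{proof}

\section{Proof of the power-law convergence of the ensemble}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $k=1$; other values only change the constants. We may assume that $\eta$ is small. Put $\ve=2\eta^{a'}$, $\rho=\ve^{c_2}$ and $\delta=\rho^{1/3}$. Let $\eta'<\eta$ be a second mesh, to be chosen very small.

Apply Corollary \ref{cor:fixed} to both meshes, with the domain and the marked points of Section \ref{sec:approx}. The two configurations can be coupled so that their patterns agree outside probability $C\ve$. Outside probability $C\rho$, the conclusions of Lemmas \ref{lem:dense} and \ref{lem:meas} also hold for both. We work on this event. Red clusters contained in $\Lambda_2$ are the same in our domain as in the plane.

Let $\cC\subset\Lambda_1$ be a red cluster of diameter at least $\delta$ in either configuration. Let $T$ be the set of marked points in its fill. By Lemma \ref{lem:dense}, $\diam T\ge\delta-2\rho$. Since the patterns agree, the other configuration has a red cluster $\cC'$ whose fill contains exactly the marked points $T$. This cluster has diameter at least $\rho$ and meets $\Lambda_{1+\ve}$. So $Z(\cC')\neq\emptyset$ by Lemma \ref{lem:dense}, and \eqref{eq:class} gives $Z(\cC')=Z(\cC)$.

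Every point of $\cC'\cap\Lambda_2$ is within $\rho$ of this set. As $\cC'$ is connected, it lies in $\Lambda_{1+\rho}$. Since $\nu_\cC=\nu_{\cC'}$, we conclude that the two clusters are within $2\rho$ in $d_H$ and that their measures are within $4\rho$ in $d_P$. Distinct clusters of diameter at least $\rho$ have disjoint sets $Z(\cdot)$, so the matching is one-to-one.

It remains to check that the partner lies in $\Lambda_1$. If it does not, then the member of the pair with mesh $\eta'$ has an extreme point (rightmost, say) within $2\rho$ of the corresponding side of $\Lambda_1$. The cluster and its blue outer boundary then give three alternating arms in a half-plane, from scale $C\rho$ to scale $\delta/8$. There are $O(1/\rho)$ possible locations. So for small $\eta'$ this has probability at most $C\rho^{-1}(\rho/\delta)^2=C\delta$.

Finally, Theorem \ref{thm:arm} shows that $\mu^{\eta'}_\cC$ is $A+o(1)$ times the measure used in \cite{CCK}. By the convergence theorem of that paper, we can choose $\eta'$ so small that the clusters of $\sC_1^{\eta'}$ of diameter at least $\delta/2$, with their measures, can be coupled with the corresponding limiting pairs $(\cC,A\mu^0_\cC)$ to within $\eta$, outside probability $\eta$.

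Glue the two couplings and compose the matchings. Outside probability $C\delta$, every cluster of diameter at least $2\delta$ in $\sC_1^\eta$ or in $\sC_1^0$ is matched, with total error at most $C\rho$. This proves the theorem with $a=a'c_2/3$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BJK} C.~Bene\v s, F.~Johansson Viklund and M.~Kozdron, \emph{On the rate of convergence of loop-erased random walk to SLE$_2$}, Comm. Math. Phys. 318 (2013).
\bibitem{BCL} I.~Binder, L.~Chayes and H.~K.~Lei, \emph{On the rate of convergence for critical crossing probabilities}, arXiv:1210.1917.
\bibitem{BR} I.~Binder and L.~Richards, \emph{Power rate of convergence of discrete curves: framework and applications}, arXiv:2407.10243.
\bibitem{CCK} F.~Camia, R.~Conijn and D.~Kiss, \emph{Conformal measure ensembles for percolation and the FK-Ising model}, arXiv:1507.01371.
\bibitem{CN06} F.~Camia and C.~M.~Newman, \emph{Two-dimensional critical percolation: the full scaling limit}, Comm. Math. Phys. 268 (2006).
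\bibitem{CN07} F.~Camia and C.~M.~Newman, \emph{Critical percolation exploration path and SLE$_6$: a proof of convergence}, Probab. Theory Related Fields 139 (2007).
\bibitem{DMMY} I.~{\DJ}ankovi\'c, M.~Markering, J.~Miller and Y.~Yuan, \emph{The scaling limit of random walk and the intrinsic metric on planar critical percolation}, arXiv:2604.14122.
\bibitem{DGLZ} H.~Du, Y.~Gao, X.~Li and Z.~Zhuang, \emph{Sharp asymptotics for arm probabilities in critical planar percolation}, Comm. Math. Phys. (2024), arXiv:2205.15901.
\bibitem{GPS} C.~Garban, G.~Pete and O.~Schramm, \emph{Pivotal, cluster, and interface measures for critical planar percolation}, J. Amer. Math. Soc. 26 (2013).
\bibitem{KeS} A.~Kemppainen and S.~Smirnov, \emph{Random curves, scaling limits and Loewner evolutions}, Ann. Probab. 45 (2017).
\bibitem{Ke} H.~Kesten, \emph{The incipient infinite cluster in two-dimensional percolation}, Probab. Theory Related Fields 73 (1986).
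\bibitem{KhS} M.~Khristoforov and S.~Smirnov, \emph{Percolation and $O(1)$ loop model}, arXiv:2111.15612.
\bibitem{LSW01} G.~Lawler, O.~Schramm and W.~Werner, \emph{Values of Brownian intersection exponents II: plane exponents}, Acta Math. 187 (2001).
\bibitem{LSW02} G.~Lawler, O.~Schramm and W.~Werner, \emph{One-arm exponent for critical 2D percolation}, Electron. J. Probab. 7 (2002).
\bibitem{LSW04} G.~Lawler, O.~Schramm and W.~Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. 32 (2004).
\bibitem{MNW} D.~Mendelson, A.~Nachmias and S.~Watson, \emph{Rate of convergence for Cardy's formula}, arXiv:1210.4201.
\bibitem{MS} J.~Miller and L.~Schoug, \emph{Existence and uniqueness of the conformally covariant volume measure on conformal loop ensembles}, arXiv:2201.01748.
\bibitem{MY} J.~Miller and Y.~Yuan, \emph{Minkowski content construction of the CLE gasket measure}, arXiv:2604.13845.
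\bibitem{No} P.~Nolin, \emph{Near-critical percolation in two dimensions}, Electron. J. Probab. 13 (2008).
\bibitem{OAI} OpenAI, \emph{Natural occupation measures for critical square-lattice FK interfaces}, preprint (2026), github.com/openai/math.
\bibitem{Sch} O.~Schramm, \emph{Conformally invariant scaling limits: an overview and a collection of problems}, Proc. ICM 2006, vol.~I.
\bibitem{Sh} S.~Sheffield, \emph{Exploration trees and conformal loop ensembles}, Duke Math. J. 147 (2009).
\bibitem{Sm} S.~Smirnov, \emph{Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits}, C. R. Acad. Sci. Paris 333 (2001).
\end{thebibliography}

\end{document}
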